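\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OK}{\mathcal O}
\newcommand{\KR}{K_{\mathbb R}}
\newcommand{\Nrm}{\mathbf N}
\newcommand{\ida}{\mathfrak a}
\newcommand{\idb}{\mathfrak b}
\newcommand{\idc}{\mathfrak c}
\newcommand{\idd}{\mathfrak d}
\newcommand{\idg}{\mathfrak g}
\newcommand{\idm}{\mathfrak m}
\newcommand{\idn}{\mathfrak n}
\newcommand{\idp}{\mathfrak p}
\newcommand{\idq}{\mathfrak q}
\newcommand{\idr}{\mathfrak r}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\Expec}{\mathbb E}

\theoremstyle{plain}
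\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Linear patterns of prime elements without nilsequences]
{Linear patterns of prime elements in number fields, without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Kai's number field version of the
Green--Tao--Ziegler theorem, with the same error term and the same
uniformity. It uses no inverse theorem for the Gowers norms, no nilmanifolds
and no transference principle. They are replaced by a Type II estimate with
polynomial bounds, proved by the Cauchy--Schwarz inequality and classical
Fourier analysis. The deepest result we quote is the classical zero-free
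region for Hecke $L$-functions, including Siegel's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Dickson and of Hardy and Littlewood predict how often
several polynomials of degree $1$ take prime values at the same time. In one
variable they contain the twin prime problem. In several variables, Green,
Tao and Ziegler \cite{GT10,GT12,GTZ} proved the predicted formula whenever no
two linear parts are proportional. Tao and Ter\"av\"ainen \cite{TT} made the
error term quantitative, and Leng \cite{Leng} saved an arbitrary power of the
logarithm. Kai \cite{Kai} extended these results to the prime elements of a
number field $K$. His theorem has been applied to rational points, to ranks
of elliptic curves and to Hilbert's Tenth Problem; see the introductions of
\cite{Kai} and \cite{AW}.

The purpose of this paper is to give a simpler proof of Kai's theorem. Let
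$\OK$ be the ring of integers of $K$ and $n=[K:\Q]$. For an ideal $\idn$, put
$\Lambda(\idn)=\log\Nrm(\idp)$ if $\idn$ is a positive power of a non-zero
prime ideal $\idp$, and $\Lambda(\idn)=0$ otherwise. In its simplest form the
theorem reads as follows.

\begin{theorem}[{Kai \cite[Theorem 1.1]{Kai}}]\label{thm:intro}
Suppose that $\psi_1,\dots,\psi_t\in\OK[X_1,\dots,X_d]$ have degree $1$ and
that no two of their linear parts are proportional over $K$. Fix a norm on
the vector space $K\otimes\R$, and let $\mathcal B_N$ be the set of elements
of $\OK$ in the ball of radius $N$. Then
\[
 \sum_{x\in\mathcal B_N^d}\prod_{i=1}^t\Lambda(\psi_i(x)\OK)
 =C_\Psi\,(\#\mathcal B_N)^d+o(N^{nd})\qquad(N\to\infty).
\]
The constant $C_\Psi$ is positive exactly when, for each non-zero prime ideal
$\idp$, some $x\in\OK^d$ satisfies $\psi_1(x)\cdots\psi_t(x)\notin\idp$.
\end{theorem}

We prove the full form \cite[Theorem 12.1]{Kai}, which is
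Theorem~\ref{thm:main} below. There the maps are only affine-linear over $\Z$
and their coefficients may grow like a power of $\log N$. The sum runs over
any convex set, the error term saves any power of $\log N$, and the target is
a fractional ideal on which the constants do not depend.

\subsection{Comparison with earlier proofs}

The proof in \cite{Kai} rests on the quasipolynomial inverse theorem of Leng,
Sah and Sawhney \cite{LSS} and on Leng's equidistribution theorem for
nilsequences \cite{Leng}. It treats Type I and Type II sums by induction on
the nilpotence step. It also uses a Cram\'er model and a Siegel model of
$\Lambda$, which require the fundamental lemma of sieve theory and the Weil
bound.

None of these ingredients appears here. The main new step is the Type II
estimate, Theorem~\ref{thm:typeII}. The number theory that we quote is
classical and is listed in Appendix~\ref{app:nt}. We know of no earlier proof
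that avoids the inverse theorem, even for $K=\Q$.

On the way to his theorem, Kai bounds the Gowers norms of $\Lambda$ minus its
Siegel model by $\exp(-(\log N)^c)$ \cite[Theorem 9.1]{Kai}. We neither need
nor reprove that intermediate estimate. As in \cite{Kai}, the constant in the
final error term is ineffective because of Siegel's theorem.

\subsection{Sources of the ideas}

The passage from $\Lambda$ to the M\"obius function through a truncated
divisor sum is that of Green and Tao \cite[\S12]{GT10}, and our use of
Vaughan's identity follows \cite{GT12}. Correlations of truncated divisor
sums go back to Goldston and Y{\i}ld{\i}r{\i}m \cite{GY}. We parametrize
ideals by elements as in \cite{Kai}. Appendix~\ref{app:vN} is a variant of
the generalized von Neumann theorems in \cite{GT10,Kai}. The relation between
correlation sequences and Gowers norms in \S\ref{sec:corr} is standard in
ergodic theory; see Frantzikinakis \cite{Fr}.

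The proof of Theorem~\ref{thm:typeII} combines three known ideas.
\begin{itemize}
\item Its overall shape is the degree lowering of Peluse \cite{Pel} and
Peluse--Prendiville \cite{PP}: one shows that the large Fourier coefficients
of the derivatives of a function lie on major arcs.
\item Lemma~\ref{lem:eigen}, which locates these coefficients, is a finitary
adaptation of Jenvey's argument \cite{Jen} that strongly stationary systems
have no irrational eigenvalues. Frantzikinakis and Host
\cite[Proposition 5.6]{FH18} used that argument in their work on Sarnak's
conjecture.
\item We extract a small prime factor by a Tur\'an--Kubilius weight, as in
the criterion of Daboussi and K\'atai \cite{Kat}. That criterion was combined
with nilsequences by Frantzikinakis and Host \cite{FH17} and, over number
fields, by Sun \cite{Sun}. We measure the weight in a Gowers norm instead of
$L^2$, which gains a power of the size of the prime. Gowers uniform weights
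are inserted into averages of correlation sequences in the same way in
\cite{FHK}.
\end{itemize}

\subsection{Notation and conventions}

Write $\KR=K\otimes\R$ and $|x|=\max_\sigma|\sigma(x)|$, where $\sigma$ runs
over the embeddings $K\to\CC$. Let $\kappa$ be the residue of $\zeta_K$ at
$1$. The symbol $\Expec$ denotes an average, $e(u)=e^{2\pi iu}$, and a
function is \emph{$1$-bounded} if its absolute value is at most $1$.

The letters $\ida,\idb,\idc$ denote non-zero fractional ideals, each with a
fixed $\Z$-basis. Other German letters denote non-zero ideals of $\OK$, and
$\idp$ is prime. Put $\ida_{\le X}=\{x\in\ida:|x|\le X\}$; it has
$\asymp X^n$ elements for $X\ge1$. For
$\theta\in\widehat\ida=\operatorname{Hom}(\ida,\R/\Z)$, let $\|\theta\|$ be
the largest distance from $\theta(v)$ to $0$ over the basis vectors $v$. The
Fourier transform is $\widehat f(\theta)=\sum_xf(x)e(\theta(x))$.

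We write $\mu$, $\tau$, $\varphi$ and $*$ for the M\"obius, divisor and
totient functions and for Dirichlet convolution on ideals. If $f$ is a
function on ideals, then $f_{\le y}$ and $f_{>y}$ are its parts supported on
norms $\le y$ and $>y$. For $x\in\ida$ we put $f^\ida(x)=f(x\ida^{-1})$ if
$x\ne0$, and $f^\ida(0)=0$.

Constants may depend on $K$, on the integers $d,t,k,m$, and on any exponent
$A$ in the hypotheses. Except in Theorem~\ref{thm:main}, they may also depend
on $\ida,\idb,\idc$. A quantity depending on $X\ge3$ is \emph{negligible} if
it is $O_{A'}((\log X)^{-A'})$ for every $A'$, uniformly in all remaining
data.

\section{Outline of proof, Gowers norms}

\begin{definition}[Gowers norm]
Let $\calC$ be complex conjugation. For $f\colon\ida\to\CC$ and
$h\in\ida^m$, put
\[
 \Delta_hf(x)=\prod_{\omega\in\{0,1\}^m}\calC^{|\omega|}f(x+\omega\cdot h),
 \qquad |\omega|=\omega_1+\dots+\omega_m .
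\]
For $m=0$ this is $f(x)$. For $m\ge1$ and $X\ge1$, define
\[
 \|f\|_{U^m(X)}^{2^m}
 =X^{-n(m+1)}\sum_{x\in\ida,\ h\in\ida^m}\Delta_h(f1_{\ida_{\le X}})(x).
\]
The right side is non-negative, since the sum over $x$ and $h_m$ is the
square of an absolute value.
\end{definition}

\subsection{From primes to the M\"obius function}

We test functions against a class $\calD_k$ of multiple correlation sequences
(\S\ref{sec:corr}). Unwinding the definitions shows that a bounded function
has small $U^{k+1}$-norm if and only if it is nearly orthogonal to $\calD_k$.
The class is closed under products, averages and dilations.

The function $\Lambda$ is the sum of a truncated divisor sum, whose
correlations can be computed (\S\ref{sec:model}), and of dilates of the
M\"obius function. So the task is to show that $\mu$ is nearly orthogonal to
$\calD_k$. We do this by induction on $k$ (\S\ref{sec:vaughan}). If it fails
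for some $D\in\calD_k$, then Vaughan's identity shows that
\[
 \Phi(a)=\Bigl|\Expec_b f(b)D(ab)\Bigr|^2
\]
has average at least $\delta$, where $f$ is a truncation of $\mu$ and
$\delta$ is a negative power of the logarithm. A single large value of $\Phi$
makes the $U^{k+1}$-norm of $f$ large. We show that many large values make
its $U^k$-norm large, which contradicts the induction hypothesis.

\subsection{Shortening one variable}

Up to a constant, $\Phi$ is itself in $\calD_k$. Its average therefore hardly
changes when we weight $a$ by its normalized number of prime divisors of size
$P=\delta^{-O(1)}$. Fixing the complementary factor of $a$, we reduce to the
case $|a|\le P$. From then on we can afford to lose powers of $P$.

\subsection{Lowering the degree}

Take $K=\Q$ for illustration. By Cauchy--Schwarz, for many $h\in\Z^{k-1}$ the
function $\Delta_hf$ has a large Fourier coefficient at a frequency $\theta$
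with the following property. For many $a$, a product
$G_a=\prod_{j=1}^mU_j^aF_j$ correlates with an approximate eigenfunction of
$S^a$ with eigenvalue $e(\theta)$. Here $S$ and the $U_j$ are commuting
transformations. Informally, $G_a$ contains the frequency $\theta/a$. But the
frequencies in such a product must be annihilated by $m$ differences in $a$,
whereas no iterated difference of $1/a$ vanishes. Clearing denominators shows
that $\theta$ is close to a rational with denominator $P^{O(1)}$. So one
$\theta$ serves for many $h$, and the $U^k$-norm of $f$ is large.

\section{Correlation sequences}\label{sec:corr}

An \emph{action} $T$ of $\ida$ is a homomorphism $x\mapsto T^x$ into the
group of invertible measure preserving maps of a probability space $Z$. We
write $T^xF=F\circ T^x$. Functions on $Z$ are measurable, and $\int$ is the
integral over $Z$.

\begin{definition}
Let $\calD_k(\ida)$ be the set of functions
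\[
 D(x)=\int\prod_{i=0}^kT_i^xF_i\qquad(x\in\ida),
\]
where $T_0,\dots,T_k$ are commuting actions of $\ida$ on some probability
space and the $F_i$ are $1$-bounded.
\end{definition}

Applying $T_0^{-x}$ under the integral, we may always take $T_0$ trivial.

\begin{lemma}[closure properties]\label{lem:closure}
We have $\calD_k\subset\calD_{k+1}$. The class $\calD_k$ is closed under
conjugation, products, pull-back by additive homomorphisms, and finite sums
$\sum c_jD_j$ with $\sum|c_j|\le1$. If $\nu$ is a complex measure on
$\widehat\ida$ of total variation at most $1$, then
$x\mapsto\int e(\xi(x))\,d\nu(\xi)$ lies in $\calD_1(\ida)$.
\end{lemma}

\begin{proof}
For products use the product of the spaces, and for sums use their weighted
disjoint union. For the last claim write $d\nu=u\,d\nu_0$ with $\nu_0$ a
probability measure and $|u|\le1$. On $\widehat\ida\times\R/\Z$, with $\nu_0$
times Lebesgue measure, take $T_1^x(\xi,z)=(\xi,z+\xi(x))$, $F_1=e(z)$ and
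$F_0=u(\xi)e(-z)$. The other claims are immediate.
\end{proof}

\begin{lemma}[iterated Cauchy--Schwarz]\label{lem:CS}
Let $m,X\ge1$. Let $T_1,\dots,T_m$ be commuting actions of $\ida$ and let
$F_1,\dots,F_m$ be $1$-bounded. For $x\in\ida$ let $H_x$ be a bounded
function on $Z$, equal to zero if $|x|>X$. Then
\begin{multline*}
 \Bigl|X^{-n}\sum_x\int H_x\prod_{i=1}^mT_i^xF_i\Bigr|^{2^m}\\
 \ll X^{-n(m+1)}\sum_{x\in\ida,\ h\in\ida^m}\int\prod_{\omega\in\{0,1\}^m}
 T_1^{-\omega_1h_1}\cdots T_m^{-\omega_mh_m}\,
 \calC^{|\omega|}H_{x+\omega\cdot h}.
\end{multline*}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the quantity inside the absolute value. Apply $T_m^{-x}$ to
the $x$-th integrand and remove $F_m$ by Cauchy--Schwarz on $Z$. Expanding
the square gives
\[
 |\Sigma|^2\le X^{-n}\sum_{v\in\ida_{\le2X}}X^{-n}\sum_x\int
 \bigl(H_x\cdot T_m^{-v}\overline{H_{x+v}}\bigr)
 \prod_{i<m}T_i^x\bigl(F_i\cdot T_i^vT_m^{-v}\overline{F_i}\bigr).
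\]
For $m=1$ this is the claim. For $m>1$, use H\"older's inequality in $v$ and
apply the case $m-1$ to each inner sum, with $h_m=v$.
\end{proof}

\begin{lemma}[duality]\label{lem:dual}
Let $f\colon\ida\to\CC$ be supported on $\ida_{\le X}$, where $X\ge1$.
\begin{enumerate}
\item For every $D\in\calD_k(\ida)$ we have
$X^{-n}\sum_xf(x)D(x)\ll\|f\|_{U^{k+1}(X)}$.
\item If $f$ is $1$-bounded and $k\ge1$, then
$\|f\|_{U^k(X)}^{2^k}\ll X^{-n}|\sum_xf(x)D(x)|$ for some
$D\in\calD_{k-1}(\ida)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{lem:CS} with $m=k+1$ and the constant functions
$H_x=f(x)$.

For (2), choose an integer $\ell\asymp X$ such that $\ell\ida$ meets
$\ida_{\le(2k+2)X}$ only in $0$. Let $\tilde f$ be the $\ell\ida$-periodic
extension of $f$. Put $Z=(\ida/\ell\ida)^k$ and
\[
 D(x)=\Expec_{h\in Z}\prod_{\omega\ne0}
 \calC^{|\omega|}\tilde f(x+\omega\cdot h).
\]
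Let $T_i^x$ add $x$ to $h_i$. Let $F_i(h)$ be the product of
$\calC^{|\omega|}\tilde f(\omega\cdot h)$ over those $\omega$ whose first
non-zero entry is the $i$-th. Then $D(x)=\int\prod_{i=1}^kT_i^xF_i$, so
$D\in\calD_{k-1}(\ida)$. By the choice of $\ell$, each cube modulo $\ell$ in
the support of $\tilde f$ lifts to a unique cube in the support of $f$. Hence
$\sum_{x,h}\Delta_hf(x)=\ell^{nk}\sum_xf(x)D(x)$.
\end{proof}

All cutoffs will be handled by the next lemma. Call
$E\subset\Z^d\cap[-X,X]^d$ \emph{tame} if it meets each line parallel to a
coordinate axis in $O(1)$ intervals. Convex sets give tame sets. So does
their intersection with $\{x\in\ida:\Nrm(x\ida^{-1})>y\}$, because on a line
the norm is the absolute value of a polynomial of degree at most $n$. Moving
by one basis vector at a time, we see that for tame $E$ and $X\ge1$,
\begin{equation}\label{eq:shift}
 \#\bigl(E\mathbin{\triangle}(E+v)\bigr)\ll\|v\|_\infty X^{d-1}
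 \qquad(v\in\Z^d).
\end{equation}

\begin{lemma}[smoothing]\label{lem:smooth}
Let $E\subset\Z^d\cap[-X,X]^d$ be tame, $X\ge1$ and $0<\eps<1$. There is a
smooth function $g$ on $\R^d$ with the following properties.
\begin{enumerate}
\item It is supported on $E+[-\eps X,\eps X]^d$, and its derivatives of order
$j\ge0$ are $O_j((\eps X)^{-j})$.
\item On $\Z^d$ we have $0\le g\le1$ and $\sum_x|1_E(x)-g(x)|\ll\eps X^d$.
\item The Fourier expansion of $g$ on $\Z^d$ has coefficients of total mass
$O(\eps^{-d/2})$. The same holds on $(\Z/\ell\Z)^d$ for any $\ell>4X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $u_0\ge0$ supported on $[-1,1]^d$ and equal to $1$ near $0$. Let
$u(x)$ be the multiple of $u_0(x/\eps X)$ with $\sum_{x\in\Z^d}u(x)=1$, and
put $g(x)=\sum_{z\in E}u(x-z)$. Then (1) is clear, and (2) follows from
\eqref{eq:shift}. By Cauchy--Schwarz and Parseval, the mass in (3) is at most
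$\|1_E\|_{\ell^2}\|u\|_{\ell^2}\ll X^{d/2}(\eps X)^{-d/2}$.
\end{proof}

\section{The truncated divisor sum model}\label{sec:model}

Let $\Psi=(\psi_1,\dots,\psi_t)$ be affine-linear maps $\Z^d\to\ida$, and let
$L$ be a positive integer. We say that $\Psi$ has \emph{level} $L$ if, for
every prime $p\nmid L$, each $\psi_i$ maps $\F_p^d$ onto $\ida/p\ida$ and
each pair $(\psi_i,\psi_j)$ with $i\ne j$ maps it onto $(\ida/p\ida)^2$. For
example, the system $(x,h)\mapsto x+\omega\cdot h$ that defines the Gowers
norm has level $1$.

For $y\in\ida$ and square-free $\idq$, define the normalized Ramanujan sums
\[
 \rho_\idp(y)=\frac{\Nrm(\idp)}{\Nrm(\idp)-1}1_{y\notin\idp\ida}-1,
 \qquad \rho_\idq=\prod_{\idp\mid\idq}\rho_\idp .
\]
The function $\rho_\idp$ is $1$-bounded and has mean $0$, and $|\rho_\idp|$
has mean $2/\Nrm(\idp)$. Also
\begin{equation}\label{eq:indicator}
 \Nrm(\idp)1_{y\in\idp\ida}=1-\varphi(\idp)\rho_\idp(y).
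\end{equation}
The local factors of $\Psi$ are
\begin{equation}\label{eq:beta}
\begin{split}
 \beta_p&=\Bigl(\frac{p^n}{\varphi(p\OK)}\Bigr)^t\Expec_{x\in\F_p^d}
 \prod_{i=1}^t\prod_{\idp\mid p}1_{\psi_i(x)\notin\idp\ida}\\
 &=\Expec_{x\in\F_p^d}\prod_{i=1}^t\prod_{\idp\mid p}
 \bigl(1+\rho_\idp(\psi_i(x))\bigr).
\end{split}
\end{equation}
The following computation supplies the main term, the Type I estimate and the
uniformity of the Tur\'an--Kubilius weight.

\begin{proposition}[correlations of divisor sums]\label{prop:divisor}
Let $H,N,R,W\ge1$, let $\Psi$ have level $L$, and let $\Omega\subset[-N,N]^d$
be convex. Let $f=\sum_\idq\gamma(\idq)\rho_\idq$, where $\gamma$ is a
function on square-free ideals that vanishes for $\Nrm(\idq)>R$. Suppose that
$|\gamma|\le H$, and that for some constant $\gamma_*$ with $|\gamma_*|\le H$
we have $|\gamma(\idq)-\gamma_*|\le1/W$ whenever $\Nrm(\idq)\le W$. Then
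$\prod_p\beta_p$ converges absolutely, and
\begin{multline*}
 \sum_{x\in\Omega\cap\Z^d}\prod_{i=1}^tf(\psi_i(x))
 =\gamma_*^t\Vol(\Omega)\prod_p\beta_p\\
 +O\Bigl(H^tN^d\bigl(L^{nt+1}W^{-1/(2nt)}+R^{2t}/N\bigr)\Bigr).
\end{multline*}
\end{proposition}

\begin{proof}
Identify a tuple $(\idq_1,\dots,\idq_t)$ of square-free ideals with the set
$I$ of pairs $(i,\idp)$ such that $\idp\mid\idq_i$. Put
$\Nrm(I)=\prod_i\Nrm(\idq_i)$ and $\gamma(I)=\prod_i\gamma(\idq_i)$. The
function $\prod_i\rho_{\idq_i}(\psi_i(x))$ is $1$-bounded and periodic modulo
$\Nrm(I)$. Let $s(I)$ be its mean. Packing $\Omega$ with cubes of side
$\Nrm(I)$ shows that its sum over $\Omega\cap\Z^d$ is
$s(I)\Vol(\Omega)+O(\Nrm(I)N^{d-1})$. Only $O(R^t)$ tuples occur, so the sum
in the statement is
\begin{equation}\label{eq:expanded}
 \Vol(\Omega)\sum_I\gamma(I)s(I)+O(H^tR^{2t}N^{d-1}).
\end{equation}

By the Chinese Remainder Theorem, $s(I)$ is the product of the values of $s$
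on the parts of $I$ above the different primes $p$. There are at most
$2^{nt}$ sets $I$ lying above $p$. Each has $\Nrm(I)\le p^{nt}$, and their
values $s(I)$ add up to $\beta_p$.

If $p\nmid L$, the random variables $\rho_\idp(\psi_i(x))$ with $\idp\mid p$
are pairwise independent. For different $i$ this is the definition of level,
and for equal $i$ it is the Chinese Remainder Theorem in $\ida/p\ida$. Hence,
for $I$ above $p$, we have $s(I)=0$ if $\#I=1$ and $|s(I)|\le4/p^2$ if
$\#I\ge2$. For $p\mid L$ we use $|s(I)|\le1$. Therefore
\begin{equation}\label{eq:rankin}
 \sum_I|s(I)|\Nrm(I)^{1/(2nt)}
 \le\prod_{p\mid L}2^{nt}p^{1/2}\prod_{p\nmid L}\bigl(1+O(p^{-3/2})\bigr)
 \ll L^{nt+1},
\end{equation}
and $\sum_Is(I)=\prod_p\beta_p$ with absolute convergence. Finally,
$\gamma(I)-\gamma_*^t$ is $O(H^t/W)$ if $\Nrm(I)\le W$, and is always
$O(H^t)$. In both cases it is $O(H^t(\Nrm(I)/W)^{1/(2nt)})$. Insert this in
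\eqref{eq:expanded} and use \eqref{eq:rankin}.
\end{proof}

Given $X\ge3$, put $R=\exp(\sqrt{\log X})$ and define, for $j=0,1$,
\begin{equation}\label{eq:model}
 M_j(y)=\sum_{\Nrm(\idd)\le R}\mu(\idd)(-\log\Nrm(\idd))^j\,1_{y\in\idd\ida}
 \qquad(y\in\ida).
\end{equation}
The function $M_1$ is our model for $\Lambda^\ida$.

\begin{corollary}\label{cor:model}
Let $N\ge X^{1/2}$.
\begin{enumerate}
\item For each $m\ge1$, the norm $\|M_0\|_{U^m(N)}$ is negligible.
\item If $\Psi$ has level $L\le(\log X)^A$ and $\Omega\subset[-N,N]^d$ is
convex, then
\[
 N^{-d}\Bigl(\sum_{x\in\Omega\cap\Z^d}\prod_{i=1}^tM_1(\psi_i(x))
 -\kappa^{-t}\Vol(\Omega)\prod_p\beta_p\Bigr)
\]
is negligible.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:indicator} we have $M_j=\sum_\idq\gamma_j(\idq)\rho_\idq$, where
\[
 \gamma_j(\idq)=\frac{\varphi(\idq)}{\Nrm(\idq)}
 \sum_{\substack{\idn+\idq=\OK\\ \Nrm(\idq\idn)\le R}}
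 \frac{\mu(\idn)}{\Nrm(\idn)}(-\log\Nrm(\idq\idn))^j\ll\log X.
\]
Let $W$ be any fixed power of $\log X$, and let $\Nrm(\idq)\le W$. By
Lemma~\ref{lem:SW} for the trivial character and partial summation, the
series converges when the condition $\Nrm(\idq\idn)\le R$ is dropped, and the
added terms have negligible sum. By Abel's theorem, the completed expression
is the $j$-th derivative at $s=1$ of
\[
 \frac{\varphi(\idq)}{\Nrm(\idq)^s\,\zeta_K(s)}
 \prod_{\idp\mid\idq}\bigl(1-\Nrm(\idp)^{-s}\bigr)^{-1}
 =\frac{s-1}{\kappa}+O_\idq\bigl((s-1)^2\bigr).
\]
So for large $X$, Proposition~\ref{prop:divisor} applies with $H\ll\log X$,
and with $\gamma_*=0$ for $j=0$ and $\gamma_*=1/\kappa$ for $j=1$. As $W$ is
an arbitrary power of $\log X$, both claims follow.
\end{proof}

\begin{corollary}[a Tur\'an--Kubilius weight]\label{cor:weight}
For all large $P$ there is a set $\calP\subset\OK_{\le P}$ with
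$\#\calP\gg P^n/\log P$, whose elements satisfy $|\sigma(\pi)|\gg P$ for all
$\sigma$, and such that the function
\[
 w(a)=\Expec_{\pi\in\calP}\Nrm(\pi\OK)1_{a\in\pi\idb}\qquad(a\in\idb)
\]
satisfies $\|w-1\|_{U^m(Y)}\ll P^{-c}$ for $Y\ge P^{1/c}$. Here $c=c(m,n)>0$.
\end{corollary}

\begin{proof}
Let $W$ be a small constant times $P^n$. Let $\calP$ contain one balanced
generator of each principal prime ideal with norm in $(W,2W]$; see (N2) and
(N3) in Appendix~\ref{app:nt}. By \eqref{eq:indicator},
$w-1=-\Expec_\pi\varphi(\pi\OK)\rho_{\pi\OK}$. Apply
Proposition~\ref{prop:divisor} with $t=2^m$, $L=1$, $\gamma_*=0$, $R=2W$ and
$H\ll\log P$. It gives
$\|w-1\|_{U^m(Y)}^t\ll(\log P)^t(P^{-1/(2t)}+P^{2nt}/Y)$.
\end{proof}

\section{The Type II estimate}\label{sec:typeII}

Throughout this section $B\ge1$. Call $\theta\in\widehat\idc$
\emph{$V$-major} if $\|q\theta\|\le V/B$ for some integer $1\le q\le V$.

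\begin{theorem}[degree lowering]\label{thm:typeII}
Given $k\ge1$, $\idb$ and $\idc$, there is a constant $C$ with the following
property. Let $0<\delta<1/2$ and $Y\ge\delta^{-C}$. Let $f$ be $1$-bounded
and supported on $\idc_{\le B}$, let $D\in\calD_k(\idb\idc)$, and suppose
that
\begin{equation}\label{eq:typeII}
 \sum_{a\in\idb_{\le Y}}\Bigl|\sum_{b\in\idc}f(b)D(ab)\Bigr|^2
 \ge\delta Y^nB^{2n}.
\end{equation}
Then, with $V=\delta^{-C}$,
\begin{equation}\label{eq:conclusion}
\begin{cases}
 |\widehat f(\theta)|\ge B^n/V\text{ for some $V$-major }\theta
   &\text{if }k=1,\\
 \|f\|_{U^k(B)}\ge1/V&\text{if }k\ge2.
\end{cases}
\end{equation}
\end{theorem}

\subsection{A common eigenvalue is major}

\begin{lemma}\label{lem:eigen}
Given $m\ge1$ and $\idc$, there is a constant $C$ with the following
property. Let $S$ be an action of $\idc$ and let $U_1,\dots,U_m$ be actions
of $\OK$, all commuting. Let $F_1,\dots,F_m$ be $1$-bounded and let
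$\theta\in\widehat\idc$. For $a\in\OK$ define a function and an operator by
\[
 G_a=\prod_{j=1}^mU_j^aF_j,\qquad
 \calA_a=\Expec_{b\in\idc_{\le B}}e(-\theta(b))S^{ab}.
\]
If $0<\eta<1/2$, $P\ge\eta^{-C}$ and
$\sum_{a\in\OK_{\le P}}\|\calA_aG_a\|_2^2\ge\eta P^n$, then $\theta$ is
$P^C$-major.
\end{lemma}

\begin{proof}
Put $H_a=\calA_a^2G_a$ for $|a|\le P$, and $H_a=0$ otherwise. These functions
are $1$-bounded. By \eqref{eq:shift} they are approximate eigenfunctions:
pointwise on $Z$,
\begin{equation}\label{eq:eigen}
 S^{av}H_a=e(\theta(v))H_a+O(|v|/B)\qquad(v\in\idc).
\end{equation}
As $\calA_a$ is self-adjoint, the hypothesis says that
$\sum_a\int H_a\overline{G_a}\ge\eta P^n$. For $u\in\OK^m$ write
$a_\omega=a+\omega\cdot u$ and
\[
 I(a,u)=\int\prod_{\omega\in\{0,1\}^m}
 U_1^{-\omega_1u_1}\cdots U_m^{-\omega_mu_m}\,\calC^{|\omega|}H_{a_\omega}.
\]
Then $|I(a,u)|\le1$, and Lemma~\ref{lem:CS} gives
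\begin{equation}\label{eq:cubes}
 P^{-n(m+1)}\sum_{(a,u)\in(\OK_{\le2P})^{m+1}}|I(a,u)|\gg\eta^{2^m}.
\end{equation}

Put
\[
 \Pi=\prod_\omega a_\omega,\qquad
 \Pi_\omega=\prod_{\omega'\ne\omega}a_{\omega'},\qquad
 Q=\sum_\omega(-1)^{|\omega|}\Pi_\omega .
\]
The polynomial $Q(a,u)$ is not zero, since
$Q(0,u)=\prod_{\omega\ne0}\omega\cdot u$. It therefore vanishes at only
$O(P^{nm})$ of the tuples in \eqref{eq:cubes}. These tuples, and those with
$|I(a,u)|<1/P$, contribute $O(1/P)$ to the left side. If $C$ is large, we can
thus fix a tuple with $Q\ne0$ and $|I(a,u)|\ge1/P$. In particular
$|a_\omega|\le P$ for all $\omega$.

Let $v\in\idc$, and apply $S^{\Pi v}$ to the integrand of $I(a,u)$. This does
not change the integral. Since $\Pi v=a_\omega\cdot\Pi_\omega v$, we may use
\eqref{eq:eigen} on every factor, and we obtain
\[
 I(a,u)=e(\theta(Qv))\,I(a,u)+O(P^{2^m-1}|v|/B).
\]
Hence $\theta(Qv)$ is within $O(P^{2^m}|v|/B)$ of $0$. Let
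$q=\Nrm(Q\OK)$. Then $q/Q\in\OK$, and both $q$ and $|q/Q|$ are at most
$P^{O(1)}$. Taking for $v$ the basis vectors of $\idc$ multiplied by $q/Q$,
we get $\|q\theta\|\le P^{O(1)}/B$.
\end{proof}

\subsection{Short dilations}

\begin{proposition}\label{prop:short}
Given $k\ge1$ and $\idc$, there is a constant $C$ with the following
property. Let $\delta$, $f$ and $D$ be as in Theorem~\ref{thm:typeII}, with
$\idb=\OK$. If \eqref{eq:typeII} holds with $Y=P\ge\delta^{-C}$, then
\eqref{eq:conclusion} holds with $V=P^C$.
\end{proposition}

\begin{proof}
Write $D(x)=\int F_0\prod_{i=1}^kT_i^xF_i$ and $S^x=T_k^{-x}$. For $a\in\OK$
and $h\in\idc^{k-1}$, put
\[
 G_{a,h}=\prod_{\omega\in\{0,1\}^{k-1}}
 T_1^{-\omega_1ah_1}\cdots T_{k-1}^{-\omega_{k-1}ah_{k-1}}\,
 \calC^{|\omega|}F_0 .
\]
For fixed $h$, this has the form $G_a$ of Lemma~\ref{lem:eigen}, with
$m=2^{k-1}$. By Bochner's theorem there is a positive measure $\nu_{a,h}$ on
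$\widehat\idc$, of mass at most $1$, such that for every finitely supported
$g$,
\begin{equation}\label{eq:spectral}
 \Bigl\|\sum_bg(b)S^{ab}G_{a,h}\Bigr\|_2^2=\int|\widehat g|^2\,d\nu_{a,h}.
\end{equation}

Apply Lemma~\ref{lem:CS} to $H_b=f(b)F_0$ and the actions $b\mapsto T_i^{ab}$
for $1\le i\le k$. In the resulting bound, the sum over $b$ and $h_k$ is the
left side of \eqref{eq:spectral} with $g=\Delta_hf$. Thus
\[
 \Bigl|B^{-n}\sum_bf(b)D(ab)\Bigr|^{2^k}
 \ll B^{-n(k+1)}\sum_{h\in(\idc_{\le2B})^{k-1}}
 \int|\widehat{\Delta_hf}|^2\,d\nu_{a,h}.
\]
Sum over $a\in\OK_{\le P}$, and use H\"older's inequality and
\eqref{eq:typeII}. Each integral is $O(B^{2n})$. So if $\eta$ is a small
constant times $\delta^{2^{k-1}}$, there are $\gg\eta B^{n(k-1)}$ values of
$h$ with
\begin{equation}\label{eq:goodh}
 \Expec_{a\in\OK_{\le P}}\int|\widehat{\Delta_hf}|^2\,d\nu_{a,h}
 \ge3\eta B^{2n}.
\end{equation}

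Let $\ell=\lceil C_1B/\eta\rceil$ and
$\Theta=\{\theta\in\widehat\idc:\ell\theta=0\}$. Every $\xi\in\widehat\idc$
is within $1/\ell$ of a point of $\Theta$. Take the constant $C_1$ so large
that $\idc_{\le B}$ injects into $\idc/\ell\idc$, and that
$\|\xi-\theta\|\le1/\ell$ implies
\begin{equation}\label{eq:near}
 \Bigl||\widehat{\Delta_hf}(\xi)|^2-|\widehat{\Delta_hf}(\theta)|^2\Bigr|
 \le\eta B^{2n},\qquad
 \Bigl|\Expec_{b\in\idc_{\le B}}e\bigl((\xi-\theta)(b)\bigr)\Bigr|\ge\frac12 .
\end{equation}
Fix $h$ satisfying \eqref{eq:goodh}, and let $\Theta_h$ be the set of
$\theta\in\Theta$ with $|\widehat{\Delta_hf}(\theta)|^2\ge\eta B^{2n}$.
Parseval's identity on $\idc/\ell\idc$ gives $\#\Theta_h\ll\eta^{-n-1}$. By
\eqref{eq:near}, the frequencies farther than $1/\ell$ from $\Theta_h$
contribute at most $2\eta B^{2n}$ to \eqref{eq:goodh}. So some
$\theta_h\in\Theta_h$ satisfies
\[
 \Expec_{a\in\OK_{\le P}}\nu_{a,h}\{\xi:\|\xi-\theta_h\|\le1/\ell\}
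 \gg\eta^{n+2}.
\]
Form $\calA_a$ with this frequency. By \eqref{eq:spectral} and the second
inequality in \eqref{eq:near}, we have
$\sum_a\|\calA_aG_{a,h}\|_2^2\gg\eta^{n+2}P^n$. If $C$ is large,
Lemma~\ref{lem:eigen} shows that $\theta_h$ is $P^{O(1)}$-major.

Since $\ell/B\le P^{O(1)}$, the grid $\Theta$ contains only $P^{O(1)}$ such
major points. By the pigeonhole principle, one of them, say $\theta$,
satisfies
\[
 \sum_{h\in\idc^{k-1}}|\widehat{\Delta_hf}(\theta)|^2\ge P^{-O(1)}B^{n(k+1)}.
\]
For $k=1$ this is the claim. For $k\ge2$ the left side equals
\[
 \sum_{v\in\idc}e(-\theta(v))\sum_{x\in\idc,\ h\in\idc^{k-1}}
 \Delta_h(\Delta_vf)(x).
\]
The inner sums are non-negative, so this is at most
$B^{n(k+1)}\|f\|_{U^k(B)}^{2^k}$.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeII}]
For $a\in\idb$ put $\Phi(a)=|B^{-n}\sum_bf(b)D(ab)|^2$. By
Lemma~\ref{lem:closure}, $\Phi$ is $O(1)$ times an element of
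$\calD_k(\idb)$. Let $P=\delta^{-C_2}$ with $C_2$ a large constant, and take
$\calP$ and $w$ from Corollary~\ref{cor:weight}. If $C$ is large in terms of
$C_2$, then Lemma~\ref{lem:dual}(1) gives
\[
 \sum_{a\in\idb_{\le Y}}(w(a)-1)\Phi(a)\ll P^{-c}Y^n.
\]
For large $C_2$ the left side is therefore at most $\delta Y^n/2$ in absolute
value. By \eqref{eq:typeII} and $\Phi\ge0$, it follows that
\[
 \frac\delta2Y^n\le\sum_{a\in\idb_{\le Y}}w(a)\Phi(a)
 \le P^n\sum_{a'\in\idb_{\le O(Y/P)}}\ \Expec_{\pi\in\calP}\Phi(\pi a').
\]
So some $a'\in\idb$ has $\Expec_\pi\Phi(\pi a')\gg\delta$, and hence
\[
 \sum_{a\in\OK_{\le P}}\Phi(aa')\ge\delta'P^n,
 \qquad\delta'\asymp\delta/\log P.
\]
This is the hypothesis of Proposition~\ref{prop:short} for the sequence
$x\mapsto D(a'x)$ in $\calD_k(\idc)$, with $\delta'$ in place of $\delta$. If
$C_2$ is large, then $P$ exceeds the required power of $1/\delta'$. We obtain
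\eqref{eq:conclusion} with $V=P^{O(1)}=\delta^{-O(1)}$.
\end{proof}

\section{Vaughan's decomposition and the M\"obius function}\label{sec:vaughan}

Fix representatives of the ideal classes. For each ideal $\idm$ write
$\ida\idm=a_\idm\idc_\idm$, where $\idc_\idm$ is a representative and
$|\sigma(a_\idm)|\asymp\Nrm(\idm)^{1/n}$ for all $\sigma$. This is possible
by (N2). For functions $u,v$ on ideals and finitely supported $D$ on $\ida$,
the substitution $x=a_\idm b$ gives
\begin{equation}\label{eq:unfold}
 \sum_{x\in\ida}(u*v)^\ida(x)D(x)
 =\sum_\idm u(\idm)\sum_{b\in\idc_\idm}v^{\idc_\idm}(b)D(a_\idm b).
\end{equation}
If $D$ is supported on $\ida_{\le X}$, the inner sum is confined to
$|b|\le B_\idm$, where $B_\idm$ is a constant times $X\Nrm(\idm)^{-1/n}$.

\begin{theorem}[orthogonality to correlation sequences]\label{thm:mobius}
Let $k\ge1$. The quantity
\[
 X^{-n}\sum_{x\in\Omega\cap\ida}\mu_{>y}^\ida(x)D(x)
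\]
is negligible, uniformly in $y\ge0$, in $D\in\calD_k(\ida)$ and in convex
sets $\Omega\subset\{x\in\KR:|x|\le X\}$.
\end{theorem}

\begin{proof}
We use induction on $k$, for all fractional ideals at once. Apply
Lemma~\ref{lem:smooth} to the set of $x\in\Omega\cap\ida$ with
$\Nrm(x\ida^{-1})>y$, taking for $\eps$ an arbitrary negative power of
$\log X$. This replaces the sum by $\sum_x\mu^\ida(x)g(x)D(x)$ with error
$O(\eps X^n)$. By Lemma~\ref{lem:closure}, $gD$ is $O(\eps^{-n/2})$ times an
element of $\calD_k(\ida)$. After enlarging $X$ by a constant factor, it
therefore suffices to show that $X^{-n}\sum_x\mu^\ida(x)D(x)$ is negligible
when $D\in\calD_k(\ida)$ is supported on $\ida_{\le X}$. We may assume that
$X$ is large.

Let $R=\exp(\sqrt{\log X})$. Vaughan's identity reads
\[
 \mu=2\mu_{\le R}-\mu_{\le R}*(\mu_{\le R}*1)+(\mu_{>R}*1)*\mu_{>R}.
\]
By (N1) and (N2), the first term contributes $O(R(\log X)^n)$ to the sum.

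\smallskip\noindent\emph{Type I case.}
Apply \eqref{eq:unfold} to the second term. Away from $b=0$, the function
$(\mu_{\le R}*1)^{\idc_\idm}$ is the function $M_0$ of \eqref{eq:model} on
$\idc_\idm$. By Lemma~\ref{lem:dual}(1), the contribution is
\[
 \ll\sum_{\Nrm(\idm)\le R}
 \Bigl(\frac{X^n}{\Nrm(\idm)}\|M_0\|_{U^{k+1}(B_\idm)}+R\Bigr).
\]
As $B_\idm\ge X^{1/2}$, Corollary~\ref{cor:model}(1) shows that this is $X^n$
times a negligible quantity.

\smallskip\noindent\emph{Type II case.}
Apply \eqref{eq:unfold} with $u=\mu_{>R}*1$ and $v=\mu_{>R}$. Split the
ideals $\idm$ into $O(\log X)$ blocks, on each of which $\idc_\idm=\idc$ is
fixed and $\Nrm(\idm)$ lies in a dyadic interval. In one block the $a_\idm$
are distinct elements of $\idb_{\le Y}$, where $\idb=\ida\idc^{-1}$ and
$Y^n\asymp\Nrm(\idm)$. The variable $b$ lies in $\idc_{\le B}$ with
$B\asymp X/Y$. Both $u$ and $v$ vanish on norms at most $R$, so we may assume
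$Y^n,B^n\gg R$.

Let $f=\mu_{>R}^\idc1_{\idc_{\le B}}$ and $\delta=(\log X)^{-A}$, with $A$
arbitrary. Suppose that \eqref{eq:typeII} holds. For large $X$ we have
$Y\ge\delta^{-C}$, so Theorem~\ref{thm:typeII} gives \eqref{eq:conclusion}.
Here $V$ is at most a fixed power of $\log B$, because
$\log B\gg\sqrt{\log X}$. For $k=1$ this contradicts
Proposition~\ref{prop:major} at scale $B$. For $k\ge2$,
Lemma~\ref{lem:dual}(2) yields $D'\in\calD_{k-1}(\idc)$ with
$|\sum_bf(b)D'(b)|\gg V^{-2^k}B^n$, which contradicts the induction
hypothesis at scale $B$.

So \eqref{eq:typeII} fails for large $X$. By Cauchy--Schwarz, $|u|\le\tau$
and (N1), the block contributes at most
\[
 \Bigl(\sum_{\Nrm(\idm)\ll Y^n}\tau(\idm)^2\Bigr)^{1/2}
 (\delta Y^nB^{2n})^{1/2}\ll\delta^{1/2}X^n(\log X)^{O(1)},
\]
where the exponent $O(1)$ does not depend on $A$. This completes the proof.
\end{proof}

\section{Simultaneous prime values of affine-linear forms}

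We write $\dot\psi$ for the linear part of an affine-linear map $\psi$.

\begin{theorem}[{simultaneous prime values; \cite[Theorem 12.1]{Kai}}]
\label{thm:main}
Let $d,t\ge1$, $A>1$ and $N\ge3$. Let $\ida$ be any non-zero fractional
ideal, and let $\psi_1,\dots,\psi_t\colon\Z^d\to\ida$ be affine-linear maps
such that:
\begin{enumerate}
\item each $\dot\psi_i$, and each restriction
$\dot\psi_i|_{\ker\dot\psi_j}$ with $i\ne j$, has finite cokernel;
\item $|\psi_i(x)|\le\Nrm(\ida)^{1/n}N(\log N)^A$ for all $i$ and all
$x\in\Z^d\cap[-N,N]^d$.
\end{enumerate}
Then for every convex set $\Omega\subset[-N,N]^d$,
\[
 \sum_{x\in\Omega\cap\Z^d}\prod_{i=1}^t\Lambda^\ida(\psi_i(x))
 =\frac{\Vol(\Omega)}{\kappa^t}\prod_p\beta_p
 +O_{K,d,t,A}\bigl(N^d(\log N)^{-A}\bigr),
\]
where $\beta_p$ is given by \eqref{eq:beta}.
\end{theorem}

\begin{remark}
In \cite{Kai} the size condition is stated in a norm-length compatible basis
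of $\ida$, that is, one in which $|y|\asymp_K\Nrm(\ida)^{1/n}\|y\|_\infty$.
The linear coefficients are assumed to be at most $(\log N)^A$, and the
constant terms at most $N(\log N)^A$. This implies (2) with $A+O_{K,d}(1)$ in
place of $A$, so Theorem~\ref{thm:main} contains Kai's statement.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\ida=a\idc$, where $\idc$ is one of our class representatives and
$|\sigma(a)|\asymp_K\Nrm(\ida)^{1/n}$ for all $\sigma$. Replacing $\ida$ by
$\idc$ and $\psi_i$ by $\psi_i/a$ changes neither side of the formula. So we
may assume that $\ida$ is a representative, and let constants depend on it.
Condition (2) now says that $|\psi_i(x)|\le X$ on $\Z^d\cap[-N,N]^d$, for
some $X\asymp N(\log N)^A$ with $X\ge N$.

The coefficients of the $\dot\psi_i$ are thus $O((\log N)^A)$. By (1), each
$\dot\psi_i$ has rank $n$ and each pair $(\dot\psi_i,\dot\psi_j)$ with
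$i\ne j$ has rank $2n$. Choose a non-zero maximal minor of each of these
matrices, and let $L$ be the absolute value of their product. Then the system
has level $L\le(\log X)^{O_A(1)}$. We may assume that $N$ is large, since
otherwise both sides are $O(1)$ by \eqref{eq:rankin}.

Let $R$ and $M_1$ be as in \eqref{eq:model}, and put
$\Lambda^\flat=\Lambda^\ida-M_1$. We claim that
\begin{equation}\label{eq:flat}
 X^{-n}\sum_{x\in\ida_{\le X}}\Lambda^\flat(x)D(x)
 \quad\text{is negligible, uniformly in }D\in\calD_t(\ida).
\end{equation}
The term $x=0$ is $O(R^2)$. Elsewhere, the identity
$\Lambda=-1*(\mu\log\Nrm)$ gives $\Lambda^\flat=-(1*v)^\ida$, where
\[
 v=\mu_{>R}\log\Nrm=\int_1^\infty\mu_{>\max(R,y)}\,\frac{dy}y .
\]
Apply \eqref{eq:unfold} with $D1_{\ida_{\le X}}$ in place of $D$. The inner
sum runs over the convex set $|a_\idm b|\le X$. It vanishes unless
$B_\idm^n\gg R$, and only $y\ll X^n$ contribute to the integral. By
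Theorem~\ref{thm:mobius} at scale $B_\idm$, the inner sum is
\[
 \ll_{A'}\frac{X^n}{\Nrm(\idm)}(\log X)(\log R)^{-A'}
\]
for every $A'$. Summing over $\Nrm(\idm)\ll X^n$ proves \eqref{eq:flat}.

On $\ida_{\le X}\setminus\{0\}$, the functions $\Lambda^\ida$, $M_1$ and
$\Lambda^\flat$ are $O(\tau^\ida\log X)$. At $0$ they are $O(R^2)$. By (N1)
and (N2), after division by a fixed power of $\log X$ each of them satisfies
$\sum_{y\in\ida_{\le X}}|f(y)|^{2t}\le X^n$. Now
\[
 \prod_i\Lambda^\ida\circ\psi_i-\prod_iM_1\circ\psi_i
 =\sum_{j=1}^t\Bigl(\prod_{i<j}\Lambda^\ida\circ\psi_i\Bigr)
 (\Lambda^\flat\circ\psi_j)\Bigl(\prod_{i>j}M_1\circ\psi_i\Bigr).
\]
By \eqref{eq:flat} and Proposition~\ref{prop:vN}, the sum of each term on the
right over $\Omega\cap\Z^d$ is $X^d$ times a negligible quantity. As $X/N$ is
at most a fixed power of $\log N$, it is $O(N^d(\log N)^{-A})$. Finally,
Corollary~\ref{cor:model}(2) evaluates the sum of $\prod_iM_1\circ\psi_i$.
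\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Apply Theorem~\ref{thm:main}, with $N$ multiplied by a constant, to
$\ida=\OK$ and the source $\OK^d\cong\Z^{nd}$. Take for $\Omega$ the $d$-th
power of the ball, so that $\Vol(\Omega)=(\#\mathcal B_N)^d+O(N^{nd-1})$.
Condition (1) holds because two non-proportional linear forms map $K^d$ onto
$K^2$. We get $C_\Psi=\kappa^{-t}\prod_p\beta_p$. The product converges
absolutely, so it is positive exactly when every $\beta_p$ is. By the Chinese
Remainder Theorem, this is the stated local condition.
\end{proof}

\appendix

\section{Recollections from algebraic number theory}\label{app:nt}

\subsection{The quoted results}

We use four classical facts. For the first three see
\cite[Chapters V, VI and XV]{Lang}.

\begin{enumerate}
\item[(N1)] The number of ideals of norm at most $X$ is
$\kappa X+O(X^{1-1/n})$. Also
\[
 \sum_{\Nrm(\idn)\le X}\tau(\idn)^m
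 \le X\prod_{\Nrm(\idp)\le X}\Bigl(1+\frac{O_m(1)}{\Nrm(\idp)}\Bigr)
 \ll X(\log X)^{O_m(1)}.
\]
\item[(N2)] By Dirichlet's unit theorem, every non-zero principal fractional
ideal has a \emph{balanced} generator $a$, meaning that
$|\sigma(a)|\asymp_K\Nrm(a\OK)^{1/n}$ for all $\sigma$. Moreover, a given
ideal equals $x\ida^{-1}$ for $O((\log X)^n)$ elements $x\in\ida_{\le X}$.
\item[(N3)] By the prime ideal theorem for ideal classes, for large $W$ there
are $\gg W/\log W$ principal prime ideals with norm in $(W,2W]$.
\item[(N4)] Let $\chi$ be a unitary Hecke character of conductor
$\mathfrak f$. Let $|\chi|$ be the norm of the differential at $1$ of its
restriction to $\KR^\times$, and put
$\mathcal Q=\Nrm(\mathfrak f)(2+|\chi|+|\operatorname{Im}s|)^n$. For every
$\eta>0$ there is $c=c(K,\eta)>0$ such that
\[
 |L(s,\chi)|\ge c\,\mathcal Q^{-\eta}
 \quad\text{whenever}\quad
 \operatorname{Re}s\ge1-c\,\mathcal Q^{-\eta}.
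\]
\end{enumerate}
Fact (N4) combines the classical zero-free region with Siegel's theorem. In
this form it is the case of trivial $\pi$ and $\pi'$ in
\cite[Theorem 1.1]{HT}.

\subsection{The M\"obius function on major arcs}

For completeness we derive the two standard consequences of (N4) that were
used above.

\begin{lemma}\label{lem:SW}
Let $\chi$ be a unitary Hecke character modulo $\idq$, and suppose that
$\Nrm(\idq)$ and $|\chi|$ are at most $(\log X)^A$. Then
\[
 X^{-1}\sum_{\Nrm(\idn)\le X,\ \idn+\idq=\OK}\mu(\idn)\chi(\idn)
\]
is negligible.
\end{lemma}

\begin{proof}
Use Perron's formula on the line $\operatorname{Re}s=1+1/\log X$, truncated
at height $T=(\log X)^{A'}$. By (N1) the error is $O(X(\log X)/T)$. The
Dirichlet series is $1/L(s,\chi)$ times Euler factors at primes dividing
$\idq$, whose product is $O(\Nrm(\idq))$ for $\operatorname{Re}s\ge1/2$.
Apply (N4) with $\eta$ small in terms of $A$ and $A'$. For large $X$, the
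series is then holomorphic and $O((\log X)^{A+1})$ in the region
$\operatorname{Re}s\ge1-(\log X)^{-1/2}$, $|\operatorname{Im}s|\le T$. Moving
the contour to the left edge of this region bounds the sum by
$O_{A'}(X(\log X)^{A+1}/T)$, and $A'$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:major}
Let $y\ge0$ and $\theta\in\widehat\ida$. Suppose that
$\|q\theta\|\le(\log X)^A/X$ for some integer $1\le q\le(\log X)^A$. Then
$X^{-n}\sum_{x\in\ida_{\le X}}\mu_{>y}^\ida(x)e(\theta(x))$ is negligible.
\end{proposition}

\begin{proof}
Let $\eps=(\log X)^{-A'}$ with $A'\ge A$ arbitrary, and let $X$ be large. By
(N1) and (N2), replacing $y$ by $\max(y,\eps X^n)$ changes the sum by
$O(\eps X^n(\log X)^n)$. The remaining $x$ satisfy $|\sigma(x)|\gg\eps X$ for
all $\sigma$. Smooth their indicator function by Lemma~\ref{lem:smooth} with
parameter $\eps^2$. On each class modulo $q\ida$, the function $\theta$ is a
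constant plus a real linear form with coefficients at most $1/(\eps X)$, and
we absorb this form into the smooth weight. So it suffices to show that, for
fixed $A'$,
\begin{equation}\label{eq:class}
 X^{-n}\sum_{x\in r+q\ida}\mu^\ida(x)g(x)
\end{equation}
is negligible. Here $r\in\ida$, and $g$ is a smooth function supported where
$\eps X\ll|\sigma(x)|\ll X$ for all $\sigma$, with derivatives of order $j$
of size $O_j((\eps^2X)^{-j})$.

We may choose $r$ in its class so that $r\ida^{-1}$ is square-free, since
otherwise the sum vanishes. Put $\idg=r\ida^{-1}+q\OK$ and $\idq=q\idg^{-1}$.
Every non-zero term has $x\ida^{-1}=\idg\idn$ with $\idn$ coprime to $q$. In
particular $r\ida^{-1}=\idg\idr$ with $\idr$ coprime to $q$. An element
$x=ru$ lies in $r+q\ida$ exactly when $u\idr$ is integral and
$u\equiv1\pmod\idq$ in the multiplicative sense.

Let $J_\idq$ be the group of fractional ideals coprime to $\idq$. Then
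\[
 G=(\KR^\times\times J_\idq)\big/
 \{(u^{-1},u\OK):u\in K^\times,\ u\equiv1\ (\mathrm{mod}\ \idq)\}
\]
is the id\`ele class group modulo $\idq$, and its characters are the Hecke
characters modulo $\idq$. Define $\iota\colon\KR^\times\to G$ by
$\iota(z)=(z/r,\idr)$. Let $\tilde g$ be the function on $G$ obtained by
summing $g$ over the fibres of $\iota$. By the previous paragraph,
\eqref{eq:class} equals
\begin{equation}\label{eq:ideals}
 \mu(\idg)X^{-n}\sum_{\Nrm(\idn)\le CX^n,\ \idn+q\OK=\OK}
 \mu(\idn)\,\tilde g(1,\idn)
\end{equation}
for a suitable constant $C$.

The map $\iota$ is open. As $\OK^\times$ is discrete in $\KR^\times$, it is
injective on a neighbourhood of $1$ that does not depend on $\idq$. Normalize
Haar measure on $G$ so that $\iota$ locally preserves a fixed Haar measure
$d^\times z$. The Fourier coefficient of $\tilde g$ at $\chi$ then has
absolute value
\[
 \Bigl|\int_{\KR^\times}g(z)\overline{\chi(z)}\,d^\times z\Bigr|
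 \ll_j\eps^{-1}(1+\eps^2|\chi|)^{-j}\qquad(j\ge0),
\]
by integration by parts. For $T\ge1$ the set $\{\chi:|\chi|\le T\}$ has dual
measure $O(T^n)$. This follows from Plancherel's theorem for the indicator
function of a ball of radius $c/T$ about the identity, with $c$ a small
constant.

Insert the Fourier expansion of $\tilde g$ in \eqref{eq:ideals}. The
coefficients with $|\chi|>\eps^{-3}$ have total mass $O_j(\eps^{j-3n-1})$ for
every $j>n$, so they contribute a negligible amount by (N1). The others have
total mass $O(\eps^{-3n-1})$, and Lemma~\ref{lem:SW} applies to each of these
characters with modulus $q\OK$.
\end{proof}

\section{The von Neumann theorem}\label{app:vN}

\begin{proposition}\label{prop:vN}
Let $\psi_1,\dots,\psi_t\colon\Z^d\to\ida$ have level $L\le X$. Let
$\Omega\subset[-X,X]^d$ be convex, with
$\psi_i(\Omega\cap\Z^d)\subset\ida_{\le X}$ for all $i$. Let
$f_1,\dots,f_t\colon\ida_{\le X}\to\CC$ satisfy $\sum_y|f_i(y)|^{2t}\le X^n$.
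Suppose that $0<\delta<1$, and that for some $i$ we have
$|\sum_yf_i(y)D(y)|\le\delta X^n$ for all $D\in\calD_t(\ida)$. Then
\[
 \sum_{x\in\Omega\cap\Z^d}\prod_{j=1}^tf_j(\psi_j(x))
 \ll\delta^{1/(2t+2d+2)}X^d.
\]
\end{proposition}

\begin{proof}
We may assume $i=1$. Choose a prime $\ell\asymp X$ with $\ell>4X$, such that
$\ida_{\le X}$ injects into $\ida/\ell\ida$. Extending by zero, regard the
$f_j$ as functions on $\ida/\ell\ida$ and $1_\Omega$ as a function on
$\F_\ell^d$. The sum is $\ell^d$ times the average of
$1_\Omega\prod_jf_j\circ\psi_j$ over $\F_\ell^d$.

Each $\psi_j$ is onto modulo $\ell$, so $|f_j\circ\psi_j|^{2t}$ has mean
$O(1)$. By H\"older's inequality, $\prod_jf_j\circ\psi_j$ has mean square
$O(1)$. Let $\eps=\delta^{1/(t+d+1)}$. Replace $1_\Omega$ by the function $g$
of Lemma~\ref{lem:smooth}, and replace $f_j$ by $f_j1_{|f_j|\le1/\eps}$ for
$j\ge2$. By Cauchy--Schwarz this changes the average by $O(\eps^{1/2})$. Now
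expand $g$ in characters. It suffices to prove
\begin{equation}\label{eq:twisted}
 \Expec_{x\in\F_\ell^d}\chi(x)f_1(\psi_1(x))\prod_{j\ge2}f_j'(\psi_j(x))
 \ll\delta
\end{equation}
for every additive character $\chi$ and all $1$-bounded $f_j'$, for then the
average is $O(\eps^{1/2}+\eps^{-t-d/2}\delta)=O(\eps^{1/2})$.

Work modulo $\ell$, and let $s$ be a linear section of $\dot\psi_1$. Since
$\ell\nmid L$, for each $j\ge2$ there is a linear section $s_j$ of
$\dot\psi_1$ with values in $\ker\dot\psi_j$. The translations
$T_j^yz=z+s(y)-s_j(y)$ are commuting actions of $\ida$ on
$Z=\psi_1^{-1}(0)$. Each $x$ is uniquely $z+s(y)$ with $z\in Z$ and
$y\in\ida/\ell\ida$, and then $\psi_1(x)=y$ and $\psi_j(x)=\psi_j(T_j^yz)$.
So the left side of \eqref{eq:twisted} is
$\ell^{-n}\sum_{y\in\ida_{\le X}}f_1(y)D(y)$, where
\[
 D(y)=\chi(s(y))\Expec_{z\in Z}\chi(z)\prod_{j\ge2}f_j'(\psi_j(T_j^yz)).
\]
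By Lemma~\ref{lem:closure} we have $D\in\calD_t(\ida)$, and
\eqref{eq:twisted} follows.
\end{proof}

\end{document}
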